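\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Z}{\mathbb{Z}}

\title[Conjugacy in ascending HNN-extensions]{Linear conjugator length and polynomial-time conjugacy in ascending HNN-extensions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ascending HNN-extension of a torsion-free hyperbolic group has linear conjugator length, and that its Conjugacy Problem is decidable in polynomial time.
In particular, this holds for all finitely generated free-by-cyclic groups and all ascending HNN-extensions of finitely generated free groups.
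\end{abstract}

\maketitle

\section{Introduction}
Once a finitely generated group is known to have decidable Conjugacy Problem, two questions remain. How long does it take to decide whether two elements are conjugate? If they are, how long must a conjugator be? The second quantity is recorded by the \emph{conjugator length function}, surveyed in \cite{BRS26}.

We study these questions for the ascending HNN-extension
\[
H\ast_\phi:=\langle H,t\mid t^{-1}xt=\phi(x),\ x\in H\rangle
\]
of a group $H$ along an injective endomorphism $\phi$. When $H$ is a finitely generated free group, the Conjugacy Problem was solved by Bogopolski, Martino, Maslakova and Ventura for surjective $\phi$ \cite{BMMV06}, and by Logan for all $\phi$ \cite{Log22}. Neither solution bounds the running time or the length of a conjugator. We bound both, and we allow $H$ to be any torsion-free hyperbolic group.

\begin{theorem}[Theorem \ref{thm:mainBODY}]
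\label{thm:main}
Let $G$ be an ascending HNN-extension of a torsion-free hyperbolic group, with a fixed finite generating set.
\begin{enumerate}
\item There is a constant $C$ such that, whenever $g,h\in G$ are conjugate, $x^{-1}gx=h$ for some $x$ with $|x|\leq C(|g|+|h|)$.
\item The Conjugacy Problem for $G$ is decidable in polynomial time.
\end{enumerate}
\end{theorem}

The linear bound cannot be improved, even for the direct product of a non-abelian free group with $\Z$. It fails without hyperbolicity, as the Heisenberg group $\Z^2\rtimes\Z$ has quadratic conjugator length (see \cite{BRS26}). The theorem concerns one group at a time: we do not compute $C$, or the algorithm, from a presentation. We do not treat base groups with torsion.

\p{Free-by-cyclic groups}
Schleimer proved that the Word Problem in $F\rtimes\Z$, with $F$ finitely generated free, is decidable in polynomial time \cite{Sch08}. Bridson, Riley and Sale obtained both conclusions of Theorem \ref{thm:main} for one family of polynomially growing automorphisms, which defines the hydra groups \cite{BRS25}, leaving open the case of a general free-by-cyclic group. Theorem \ref{thm:main} settles that case.

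The theorem also covers groups with exponential Dehn function, such as the one-relator group $\langle a,t\mid t^2at^{-2}=a^2\rangle$ of Dru\c{t}u and Sapir \cite{DS05}, and the groups $\BS(1,n)$, where the linear bound is due to Sale \cite{Sal16}. A theorem of Linton \cite{Lin25} lets us remove the restriction on the rank of the free group.

\begin{corollary}[Corollary \ref{cor:freeBODY}]
\label{cor:free}
Both conclusions of Theorem \ref{thm:main} hold for every finitely generated subgroup of an ascending HNN-extension of a free group of arbitrary rank.
\end{corollary}

\p{Hyperbolic base groups}
If $H$ is a surface group then $H\ast_\phi$ is a $3$-manifold group, and decidability follows from work of Pr\'eaux \cite{Pre06}. Martino has recently treated the Conjugacy Problem for cyclic extensions of one-ended hyperbolic groups \cite{Mar26}. To our knowledge, even decidability is new in the generality of Theorem \ref{thm:main}.

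\p{Dynamics of endomorphisms}
For an endomorphism $\psi$ of $H$, elements $u,v\in H$ are \emph{$\psi$-twisted conjugate} if $u=x^{-1}v\psi(x)$ for some $x\in H$. Brinkmann's algorithm \cite{Bri10} and its extension by Logan \cite{Log22} compare the orbits of two elements of a free group. For a fixed injective endomorphism we obtain the following quantitative version.

\begin{theorem}[Theorem \ref{thm:dynamicsBODY}]
\label{thm:dynamics}
Let $\phi$ be an injective endomorphism of a torsion-free hyperbolic group $H$. Given $u,v\in H$ and $n\geq0$, one can decide, in time polynomial in $|u|+|v|+n$, whether $\phi^p(u)$ is $\phi^n$-twisted conjugate to $\phi^q(v)$ for some $p,q\geq0$. If so, then $p$ and $q$ can be chosen to be at most $C(|u|+|v|+n)$, where $C$ depends only on $H$ and $\phi$.
\end{theorem}

Our treatment of non-surjective maps rests on Mutanguha's automorphic expansions \cite{Mut21,Mut22}, as does Logan's. Mutanguha constructs these for free groups. We adapt his bounded cancellation argument to hyperbolic groups, at the price of changing the base group. Lemma \ref{lem:special} is a form of the pullback stability in \cite{Mut21,Log22}, and is close in spirit to Moss\'e's recognisability theorem \cite{Mos92}. The retractions in Sections \ref{sec:auto} and \ref{sec:conj} are modelled on those of Mitra \cite{Mit98}, and the second tree in Lemma \ref{lem:trees} is analogous to one used by Andrew and Martino \cite{AM22}.

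\p{Outline of the paper}
Section \ref{sec:prelim} fixes notation and records the results we quote. In Section \ref{sec:auto} we prove Theorem \ref{thm:main} for automorphisms. In Section \ref{sec:expansions} we construct automorphic expansions, and in Section \ref{sec:conj} we use them to reduce the general case to that of automorphisms. Section \ref{sec:main} deduces the results stated above.

\section{Preliminaries}
\label{sec:prelim}
Let $G=H\ast_\phi$. The \emph{height} is the homomorphism $\hgt:G\to\Z$ with $\hgt(t)=1$ and $\hgt(H)=0$. Its kernel is $K=\bigcup_{i\geq0} t^iHt^{-i}$, and we extend $\phi$ to $K$ by $\phi(x)=t^{-1}xt$. If $\phi$ is an automorphism of $H$ then $K=H$, and we write $G=H\rtimes\Z$.

We write $a\lesssim b$, or $a=O(b)$, if $|a|\leq C(b+1)$ for a constant $C$ depending only on the group and on choices fixed in advance. In each argument $N$ bounds the lengths of the given elements, and an element $g$ is \emph{short} if $|g|\lesssim N$. We call a finitely generated group \emph{efficient} if it satisfies both conclusions of Theorem \ref{thm:main}. This does not depend on the generating set, and hyperbolic groups are efficient \cite[III.$\Gamma$.2]{BH99}.

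\p{Compressed words}
A \emph{compressed word} is a word given by a straight-line program. In polynomial time one can count occurrences of a letter in such a word, cut it at a position given in binary, and test two such words for equality; see \cite{Loh14}.

\begin{theorem}[Holt--Lohrey--Schleimer, \cite{HLS24}]
\label{thm:HLS}
In a fixed hyperbolic group one can, in polynomial time, compute a compressed word for the shortlex representative of a compressed word, and decide whether two compressed words represent conjugate elements.
\end{theorem}

A word of length $N$ in $H\ast_\phi$ can be rewritten as $t^iut^{-j}$, where $0\leq i,j\leq2N$ and $u$ is a product of at most $N$ images of generators of $H$ under powers $\phi^k$ with $k\leq 2N$. Thus $u$ has a straight-line program of size $O(N)$, and the logarithm of its length in $H$ is $O(N)$. When $H$ is hyperbolic, it follows that the Word Problem in $H\ast_\phi$ is decidable in polynomial time.

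\p{Relative hyperbolicity}
An automorphism $\phi$ of $H$ is \emph{polynomially growing} if, for each $h\in H$, the length of a shortest conjugate of $\phi^n(h)$ is bounded by a polynomial in $n$.

\begin{theorem}[Dahmani--Krishna, \cite{DK23}]
\label{thm:DK}
If $H$ is torsion-free hyperbolic, then $H\rtimes\Z$ is hyperbolic relative to finitely many subgroups $P\rtimes\Z$, where $P\leq H$ is quasiconvex and $\Z$ acts on $P$ by a polynomially growing automorphism.
\end{theorem}

\begin{theorem}[Antol\'in--Sale, \cite{AS16}; Bumagin, \cite{Bum15}]
\label{thm:relhyp}
A finitely generated group which is hyperbolic relative to finitely many efficient subgroups is efficient.
\end{theorem}

The first reference gives the bound on conjugator length, and the second the bound on time. We also need two elementary facts.

\begin{lemma}
\label{lem:hyp}
Let $H$ be torsion-free hyperbolic, let $h,w\in H$, and let $k,l\in\Z$.
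\begin{enumerate}
\item If $h$ and $w$ do not commute, then $|k|\lesssim|h|+|w|+|h^kw^l|$.
\item If $h\neq w$, then $|k|\lesssim|h|+|w|+|h^{-k}w^k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stable lengths of non-trivial elements are bounded away from zero, so $|k|\lesssim|h^k|$ for $h\neq1$. For (1) it therefore suffices to show that geodesics from $1$ to $h^{-k}$ and to $w^l$ fellow travel for a distance $\lesssim|h|+|w|$. Fix $M$, and suppose that they fellow travel for a distance much greater than $M(|h|+|w|+1)$. Then $h$ and $w$ act on the middle of this segment as approximate translations, so the commutators $[h^i,w]$ with $1\leq i\leq M$ all move its midpoint by an amount bounded in terms of the hyperbolicity constant. If $M$ is large enough, two of them are equal. Then $w$ commutes with a non-zero power of $h$, and hence with $h$.

Part (2) follows from (1) unless $h$ and $w$ commute, and then $h^{-k}w^k=(h^{-1}w)^k$.
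\end{proof}

\begin{lemma}
\label{lem:centre}
If $H$ is hyperbolic and $G=H\rtimes\Z$ has a central element $z$ of non-zero height, then $G$ is efficient and $H$ is undistorted in $G$.
\end{lemma}

\begin{proof}
The quotient $Q=G/\langle z\rangle$ contains $H$ with finite index, so it is hyperbolic and $H$ is undistorted. An element of $G$ is determined by its height and its image in $Q$. Hence any lift of a conjugator in $Q$ is a conjugator in $G$, provided that the two given elements have equal heights.
\end{proof}

\section{Automorphisms}
\label{sec:auto}
In this section we prove the following.

\begin{theorem}
\label{thm:auto}
If $H$ is torsion-free hyperbolic, then $H\rtimes\Z$ is efficient.
\end{theorem}

By Theorems \ref{thm:DK} and \ref{thm:relhyp}, we may assume throughout the section that $\phi$ is polynomially growing. We argue by induction on the rank of $H$, and we carry along a second property. Say that $G=H\rtimes\Z$ has \emph{property \textup{(S)}} if there is $J\geq1$ such that, whenever $\hgt(s)=\hgt(s')\neq0$ and $s^J\neq s'^J$,
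\[
|k|\lesssim|s|+|s'|+|s^{-k}s'^k|\qquad\text{for all }k\in\Z.
\]
Any multiple of $J$ will also do. In proving this inequality we may replace $s$ and $s'$ by a fixed power, and we may assume that $k$ is divisible by a fixed integer: each change alters the right-hand side by $O(|s|+|s'|)$.

\subsection{Invariant trees}
We write $G_v$ and $H_v$ for the stabilisers of a vertex $v$ in $G$ and in $H$, and likewise for edges.

\begin{lemma}
\label{lem:trees}
If $H\neq1$, then $G$ acts without inversions on a tree $T$, with finitely many $H$-orbits of edges, in one of the following two ways.
\begin{enumerate}
\item[(I)] The group $H$ acts freely on edges, and each $H_v$ is a proper free factor of $H$.
\item[(II)] Each edge joins a \emph{Seifert} vertex to a \emph{cyclic} vertex. For some $m\geq1$, the Seifert vertices $v$ are labelled injectively and equivariantly by elements $z_v$ of height $m$, so that $G_v$ is the centraliser of $z_v$; moreover $H_v$ is quasiconvex. The cyclic vertices $c$ are labelled injectively and equivariantly by maximal cyclic subgroups $H_c=\langle w_c\rangle$ of $H$, so that $G_c$ is the normaliser of $H_c$. Every edge $e$ at $c$ has $H_e=H_c$.
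\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $H$ is not one-ended. Represent $\phi$ by a relative train track map on a minimal graph of groups for the Grushko decomposition \cite{CT94,Lym22}, and collapse all strata below the top one. This gives a non-trivial $H$-tree $T$ with trivial edge stabilisers, and a $\phi$-equivariant map $f:T\to T$ which has irreducible transition matrix and whose iterates are injective on each edge. If the Perron--Frobenius eigenvalue exceeded $1$, some $f^k(e)$ would contain two coherently oriented translates of one edge, and the element carrying one to the other would grow exponentially. So the matrix is a permutation matrix, $f$ is bijective on edges, and $f$ is an automorphism of $T$. The action therefore extends to $G$, and after subdividing we have (I).

Suppose that $H$ is one-ended. Then $G$ acts on the canonical JSJ tree of $H$ \cite{Bow98}. A power of $\phi$ acts on each rigid vertex group as an inner automorphism, and on each surface vertex group as a mapping class \cite{Lev05}. Polynomial growth excludes pseudo-Anosov components. Refine the surface vertices along the canonical reduction systems, and pass to the tree of cylinders for commensurability \cite{GL11}. We obtain a bipartite $G$-tree $T'$. Its vertices $c$ of one kind have distinct maximal cyclic stabilisers $H_c$. For a suitable $m$, each vertex $v$ of the other kind has non-elementary $H_v$, centralised by a unique element $z_v$ of height $m$. This element fixes $v$. It centralises a power of $w_c$ for each neighbour $c$, and so it centralises $w_c$.

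It remains to merge vertices with the same label. Suppose $z=z_v=z_{v'}$, and let $c,u,c'$ be consecutive vertices of $[v,v']$ with $u$ non-cyclic. Then $z_u^{-1}z\in H$ normalises both $H_c$ and $H_{c'}$, so it is trivial. Hence the stars of the vertices with label $z$ form a subtree $Y_z$, and two distinct such subtrees share at most one cyclic vertex. Let $T$ be the incidence tree of the subtrees $Y_z$ and the cyclic vertices. The $H$-stabiliser of $Y_z$ is quasiconvex, since it is a vertex group in a splitting of $H$ over cyclic groups \cite{Bow98}. The other assertions of (II) follow from the construction.
\end{proof}

In case (I), the height is injective on edge stabilisers, which are infinite cyclic. We fix $d\geq1$ such that each $G_e$ contains an element of height $d$, and we call this element $s_e$. Each $G_v$ has the form $H_v\rtimes\Z$ with a polynomially growing automorphism. By induction we may assume that these groups are efficient and have property (S), with a common constant $J$.

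In case (II), the vertex groups are efficient by Lemma \ref{lem:centre}, and we have the following.
\begin{enumerate}
\item[(a)] The element $z_v$ fixes every edge at $v$. The elements of $G_v$ of height divisible by $m$ form the group $\langle z_v\rangle\times H_v$.
\item[(b)] If $v\neq v'$ are neighbours of $c$, then $z_{v'}=z_vw_c^r$ with $r\neq0$. The elements of $G_c$ of height divisible by $m$ form the group $A_c=\langle z_v,w_c\rangle\cong\Z^2$, which fixes every edge at $c$.
\item[(c)] If $g$ fixes two edges at a Seifert vertex $v$, then $g^m=z_v^{\hgt(g)}$. Hence no non-trivial element of $H$ fixes a path of length $3$, and, by (b), no non-trivial element of $G$ fixes a path of length $5$.
\end{enumerate}

In both cases the edge groups are undistorted in $G$. In case (I) this is seen from the height. In case (II), let $\pi:H\to\langle w_c\rangle$ be a nearest point projection. Conjugation by $z_v$ is a quasi-isometry of $H$ which fixes $\langle w_c\rangle$ pointwise, so it commutes with $\pi$ up to bounded error. Therefore $z_v^kh\mapsto z_v^k\pi(h)$ is a Lipschitz retraction of the finite index subgroup $H\rtimes\langle z_v\rangle$ onto $A_c$.

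Fix representatives for the $G$-orbits of vertices and edges, and call them \emph{standard}. Fix a base vertex $o$. A vertex or edge is \emph{near} if it is a translate of a standard one by a short element.

\begin{lemma}
\label{lem:near}
\begin{enumerate}
\item The geodesic between two near vertices has length $O(N)$, and consists of near vertices and edges. It can be computed in polynomial time.
\item If $v$ is standard, then a word of length $N$ representing an element of $G_v$ can be rewritten, in polynomial time, as a word of length $O(N)$ in the generators of $G_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Edge groups are undistorted and have polynomial growth. So we can test membership in them, and rewrite their elements, by trying polynomially many candidates. In particular, we can test two near edges for equality.

For each generator $a$, fix a path from $o$ to $ao$. A word of length $N$ then defines a path of length $O(N)$ whose edges are near. Removing backtracks proves (1).

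For (2), take $v$ as the base vertex and cut the closed path at its visits to $v$. Each excursion leaves and returns through the same edge. So the corresponding subword represents, up to bounded factors, an element in the stabiliser of one of finitely many edges at $v$. Rewrite it there. This multiplies its length by at most a constant, and the subwords concerned are disjoint.
\end{proof}

Applying this to $[o,go]$ and $[go,g^2o]$, we can find, for a short element $g$, either a near fixed vertex or a fundamental domain for its axis consisting of near edges.

\begin{lemma}
\label{lem:turn}
Let $e$ be a near edge at a vertex $v$, let $s\in G_v$ be short, and suppose that $s^ke$ is near. Then $|k|\lesssim N$ in each of the following situations:
\begin{enumerate}
\item we are in case \textup{(I)}, $\hgt(s)=nd\neq0$, and $s^J\neq s_e^{nJ}$;
\item we are in case \textup{(II)}, $v$ is a Seifert vertex, and $s\in H_v\setminus H_e$.
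\end{enumerate}
\end{lemma}

\begin{proof}
Write $e=ye_0$ and $s^ke=y'e_0$, with $e_0$ standard and $y,y'$ short. Then $a=y'^{-1}s^ky$ lies in $G_{e_0}$. After conjugating by a short element we may assume that $v$ is standard, and by Lemma \ref{lem:near} lengths in $G_v$ are then comparable to lengths in $G$.

In (1), $a$ has height $knd+O(N)$, so $a=a's_{e_0}^{kn}$ with $a'$ short. Hence $s^ks_e^{-kn}=y'a'y^{-1}$ is short. As $s_e^n$ is short too, property (S) for $G_v$ gives the result.

In (2), $a$ has height $O(N)$, so $a$ is a short element times an element of $H_{e_0}$. Hence $s^kw^l$ is short for some $l$, where $w$ is a generator of $H_e$, which is short. Since $H_e$ is maximal cyclic, $s$ and $w$ do not commute. By Lemma \ref{lem:centre} we may measure lengths in $H_v$, and Lemma \ref{lem:hyp}(1) applies.
\end{proof}

\subsection{The inductive step}
The trivial case $H=1$ starts the induction, and the next two lemmas complete the proof of Theorem \ref{thm:auto}.

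\begin{lemma}
$G$ has property \textup{(S)}.
\end{lemma}

\begin{proof}
Let $s\neq s'$ have the same non-zero height, put $b=s^{-k}s'^k$, and put $N=|s|+|s'|+|b|$. Let $\tau$ and $\tau'$ be the translation lengths of $s$ and $s'$ in $T$. Then
\[
d(o,s^ko)=|k|\tau+O(N),\quad d(o,s'^ko)=|k|\tau'+O(N),\quad d(s^ko,s'^ko)\lesssim N.
\]
If $\tau\neq\tau'$, it follows that $|k|\lesssim N$. If $\tau=\tau'>0$, it follows that the two axes share a segment of length at least $|k|\tau-O(N)$, along which $s$ and $s'$ translate in the same direction. This segment is shorter than $\tau+3$, since otherwise $s^{-1}s'\in H\setminus\{1\}$ would fix a path of length $3$. Again $|k|\lesssim N$.

So suppose that $s$ and $s'$ fix near vertices $v$ and $v'$. The geodesics $[v,v']$ and $s^{-k}[v,v']=[v,bv']$ both consist of near edges.

In case (I), pass to $d$-th powers, so that the common height is $nd$. Assume that $s^J\neq s'^J$ and that $J$ divides $k$. Let $e_1,\ldots,e_l$ be the edges of $[v,v']$, and put $s_0=s$, $s_i=s_{e_i}^n$ and $s_{l+1}=s'$. These elements are short. Let $i$ be least with $s_i^J\neq s_{i+1}^J$, so that $s_i^k=s^k$. If $i<l$, apply Lemma \ref{lem:turn}(1) to $s_i$ and $e_{i+1}$. If $i=l$, then $s_l^{-k}s'^k=b$, and we apply property (S) in $G_{v'}$. This proves (S) with constant $dJ$.

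In case (II), pass to $m$-th powers, and assume that these are distinct. By (b) we may take $v$ and $v'$ to be Seifert vertices. If $s$ fixes $v'$, then $s=z_{v'}^jh$ and $s'=z_{v'}^jh'$ with $h\neq h'$ short elements of $H_{v'}$. As $b=h^{-k}h'^k$, Lemma \ref{lem:hyp}(2) applies. Otherwise let $e$ be the first edge of $[v,v']$ which $s$ does not fix. By (b), its initial vertex $u$ is a Seifert vertex. By (a), $s=z_u^jh$ with $h\in H_u\setminus H_e$ short, and $h^{-k}e=s^{-k}e$ is near. Now apply Lemma \ref{lem:turn}(2). This proves (S) with constant $m$.
\end{proof}

\begin{lemma}
$G$ is efficient.
\end{lemma}

\begin{proof}
Let $g,h\neq1$ have length at most $N$. We may assume that both are hyperbolic or both are elliptic.

\emph{Hyperbolic elements.} Suppose that $x^{-1}gx=h$. Let $e$ be an edge in a near fundamental domain for $g$. Multiplying $x$ on the right by a power of $h$, we may assume that $x^{-1}e$ lies in a near fundamental domain for $h$. Then $x\in G_ex_1$ for some short $x_1$. Moreover, if $e'$ is an edge of the axis of $g$ at bounded distance from $e$, then $e'$ and $x^{-1}e'$ are near. We show that, for a suitable $e$, the element $x$ can be taken to be short.

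In case (I), adjust $x_1$ so that $x=s_e^kx_1$. Suppose that the axis has consecutive edges $e,e'$ with $s_e^J\neq s_{e'}^J$, and use this $e$. As $s_e^{-k}e'=x_1x^{-1}e'$ is near, Lemma \ref{lem:turn}(1) gives $|k|\lesssim N$. If there are no such edges, then $s_e^J=s_{ge}^J=gs_e^Jg^{-1}$, so we may reduce $k$ modulo $J$.

In case (II), let $e$ join $v$ to the cyclic vertex $c$, and let $v'$ be the other neighbour of $c$ on the axis. Let $e_1$ and $e_2$ be the edges of the axis at $v$ and $v'$ which do not contain $c$. Adjust $x_1$ so that $x=ax_1$ with $a\in A_c$. By (b),
\[
a^{-1}=z_v^jw_c^i=z_{v'}^jw_c^{i-rj},\qquad r\neq0.
\]
The edges $a^{-1}e_1=w_c^ie_1$ and $a^{-1}e_2=w_c^{i-rj}e_2$ are near. Lemma \ref{lem:turn}(2) gives $|i|\lesssim N$ and $|i-rj|\lesssim N$, and so $|j|\lesssim N$. As $z_v$ and $w_c$ are conjugates of fixed elements by short elements, $a$ is short.

Thus there is a short conjugator of the form $yay'^{-1}$, where $ye_0$ and $y'e_0$ lie in the two fundamental domains, $e_0$ is standard, and $a\in G_{e_0}$ is short. There are polynomially many such words, and we test each of them.

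\emph{Elliptic elements.} After conjugating by short elements, $g\in G_v$ and $h\in G_{v'}$ with $v,v'$ standard. If $x^{-1}gx=h$, then $g$ fixes the geodesic from $v$ to $xv'$. Write its edges as $y_1e_1,\ldots,y_le_l$ with each $e_i$ standard, and put $g_i=y_i^{-1}gy_i\in G_{e_i}$.

We can choose the $y_i$ so that each $g_i$ is short. In case (I) this is automatic, since $\hgt(g_i)=\hgt(g)$. In case (II), $G_{e_i}=\langle w\rangle\rtimes\langle s\rangle$, and $g_i=w^as^b$ with $|b|\lesssim N$. If $s^b$ inverts $w$, conjugating by a power of $w$ makes $a\in\{0,1\}$. Otherwise $g_i^k=w^{ak}s^{bk}$. As $G_{e_i}$ is undistorted, $|a|$ is then bounded by a multiple of the stable length of $g$, which is at most $N$.

Now form a finite graph. Its nodes are $g$, $h$, and the two images in standard vertex groups of each short element of a standard edge group. Join the two images of each such element, and join two nodes of the same vertex group if they are conjugate in that group. By Lemma \ref{lem:near}, and efficiency of the vertex groups, this graph can be built in polynomial time, and each of its edges is realised by a short conjugator. We have shown that $g$ and $h$ are conjugate exactly when they are connected in the graph. If so, they are connected by a path of bounded length. Indeed, in case (II) we have $l\leq4$ by (c), while in case (I) the element $g_i$ is determined by $e_i$, so the path visits boundedly many nodes.
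\end{proof}

\section{Automorphic expansions}
\label{sec:expansions}
Let $G$ be an ascending HNN-extension of a torsion-free hyperbolic group. A \emph{base} for $G$ is a finitely generated subgroup $H\leq K$ with $\phi(H)\leq H$ and $K=\bigcup_it^iHt^{-i}$. Then $G=H\ast_\phi$. A finitely generated $\phi$-invariant subgroup of $K$ which contains some $\phi^k(H)$ is again a base.

An \emph{automorphic expansion} for $H$ is a non-trivial cocompact $H$-tree $T$ with trivial edge stabilisers, together with an injective map $f:T\to T$ satisfying $f(hx)=\phi(h)f(x)$, such that:
\begin{enumerate}
\item[(E1)] $f$ sends vertices to vertices, and sends each edge linearly onto an edge path;
\item[(E2)] for some $\mu\geq1$, the image of every edge under $f^\mu$ has at least two edges;
\item[(E3)] $\phi(H_v)=H_{f(v)}$ whenever $H_v\neq1$.
\end{enumerate}

\begin{theorem}
\label{thm:expansion}
$G$ has a hyperbolic base $H$ such that either $\phi(H)=H$, or $H$ has an automorphic expansion.
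\end{theorem}

\subsection{Choosing the base}
A \emph{marking} is a base $H$ with a decomposition $H=A_1\ast\cdots\ast A_n\ast F_r$, where $A_i\neq1$ and $F_r$ is free of rank $r$, and with the following extra data. Call the $H$-conjugates of the $A_i$ \emph{factors}. Some conjugacy classes of factors are designated \emph{good}. We require that each good factor is hyperbolic and is mapped by $\phi$ onto a good factor, and that some power of $\phi$ maps every factor into a good factor. The \emph{complexity} of the marking is $(r,n)$, ordered lexicographically.

The Grushko decomposition of the original base is a marking. Indeed, $\phi$ maps each one-ended factor into a factor, and we call a factor good if its conjugacy class is periodic under this map. Good factors are mapped onto good factors because one-ended torsion-free hyperbolic groups are co-Hopfian \cite{Sel97}.

Given a marking, let $T_0$ be a minimal $H$-tree with trivial edge stabilisers whose non-trivial vertex stabilisers are the factors. A finitely generated $\Lambda\leq H$ has a Kurosh decomposition $\Lambda_1\ast\cdots\ast\Lambda_a\ast F_b$, whose \emph{pieces} $\Lambda_i$ are non-trivial intersections of $\Lambda$ with factors. We use the following standard consequence of folding: if $\Lambda$ is generated by $a_0$ elliptic subgroups and $b_0$ further elements, then $b\leq b_0$ and $a+b\leq a_0+b_0$.

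The \emph{saturation} of $\Lambda$ is the smallest subgroup which contains $\Lambda$ and contains every good factor that it meets non-trivially. It is obtained by repeatedly adjoining a good factor which properly contains a piece. Each such step either lowers the number of orbits of edges in an invariant cocompact subtree, or else causes no folding and lowers the number of such pieces. So the process terminates, and it increases neither $b$ nor $a+b$.

\begin{lemma}
\label{lem:marking}
There is a marking of minimal complexity in which every factor is good. For such a marking, the preimage in $H$ of a factor under $\phi$ is either trivial or a factor.
\end{lemma}

\begin{proof}
Take a marking of minimal complexity $(r,n)$, and take $k$ such that $\phi^k$ maps every factor into a good factor. Let $H'$ be the saturation of $\phi^k(H)$. The preimage of $H'$ in $H$ is saturated and contains $\phi^k(H)$, so $\phi(H')\leq H'$. Thus $H'$ is a base. Its Kurosh decomposition is a marking, in which the good factors are the good factors of $H$ contained in $H'$. Let $(r',n')$ be its complexity.

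Killing the good factors of $H'$ leaves a group generated by $r$ elements. This group is the free product of $F_{r'}$ and the remaining pieces. As $r'\geq r$ by minimality, Grushko's theorem shows that $r'=r$ and that there are no remaining pieces. Also $n'+r'\leq n+r$, so $H'$ has minimal complexity.

Now suppose that all factors of $H$ are good. The groups $\phi(A_i)$ are pieces of $\phi(H)$, and killing them leaves $F_r$. If $\phi(H)$ had any other piece, its Kurosh decomposition would have $b<r$. Its saturation would then be a marking of smaller complexity. So every factor meeting $\phi(H)$ non-trivially is the image of a factor.
\end{proof}

Fix a marking as in Lemma \ref{lem:marking}; note that $H$ is hyperbolic. If $H$ is trivial or is a factor, then $\phi(H)=H$. If $H\cong\Z$ and $\phi$ is multiplication by $d\neq\pm1$, then $x\mapsto dx$ on the real line is an automorphic expansion. We exclude these cases from now on.

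Let $S_k\subseteq T_0$ be the minimal subtree of $\phi^k(H)$, and put $\Gamma_k=S_k/\phi^k(H)$. By Lemma \ref{lem:marking}, $\phi^k$ takes hyperbolic elements to hyperbolic elements, and $\phi^k(H)$ meets each factor either trivially or in the whole factor. The graph $\Gamma_k$ has first Betti number $r$ and has $n$ \emph{marked} vertices, namely those with non-trivial group. Let $\gamma_k$ be the least translation length of a hyperbolic element of $\phi^k(H)$.

\begin{lemma}
\label{lem:girth}
$\gamma_k\to\infty$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The sequence is non-decreasing. We suppose that it is bounded by $L$, and construct a marking of smaller complexity.

The group $H$ acts on the set of nested sequences of cosets $\xi=(\xi_k)_{k\geq0}$, where $\xi_k=x_k\phi^k(H)$. The stabiliser $H_\xi=\bigcap_kx_k\phi^k(H)x_k^{-1}$ acts on $S_\xi=\bigcap_kx_kS_k$. The cells of $\Gamma_k$ are the $H$-orbits of pairs consisting of a coset $x\phi^k(H)$ and a cell of $xS_k$. So there is a natural map
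\[
\bigsqcup_{[\xi]}S_\xi/H_\xi\longrightarrow\varprojlim\Gamma_k,
\]
where $[\xi]$ ranges over $H$-orbits. It is bijective on edges, because $H$ acts freely on the edges of $T_0$. It is also injective on vertices. For suppose that $(\xi,v)$ and $(\xi',v')$ have the same image. The sets $\{h\in H\mid hv=v',\ h\xi_k=\xi'_k\}$ are non-empty and nested, and each is a coset of $H_v$ or a single element. So their intersection is non-empty. Similarly, a vertex of $S_\xi/H_\xi$ is marked if and only if its image in every $\Gamma_k$ is marked. Consequently, each finite subgraph of the left-hand side embeds in $\Gamma_k$ for large $k$, with the same vertex groups.

The non-constant closed edge paths in $\Gamma_k$ of length at most $L$ which backtrack only at marked vertices form an inverse system of non-empty finite sets. An element of the inverse limit is a path of the same kind in some $S_\xi/H_\xi$. Thus some $H_\xi$ contains a hyperbolic element.

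Let $\Delta$ be the disjoint union of the cores of the graphs of groups $S_\xi/H_\xi$ with $H_\xi\neq1$. By the embedding property, $\Delta$ has at most $n$ marked vertices and first Betti number at most $r$. So $\Delta$ is finite, and it embeds in some $\Gamma_k$. Collapse its components in $\Gamma_k$. This gives a free product decomposition of the base $\phi^k(H)$, whose factors are the groups $H_\xi\neq1$ with $\xi_k=\phi^k(H)$, together with some of the old factors. Some component of $\Delta$ contains a cycle or two marked vertices, so the new decomposition has complexity less than $(r,n)$.

Designate the factors $H_\xi$ as good. They are hyperbolic, being free products of old factors and a free group. Define $\phi(\xi)$ by $\phi(\xi)_{j+1}=\phi(\xi_j)$. Then $\phi(H_\xi)=H_{\phi(\xi)}$, and $\phi(\xi)_k=\phi^k(H)$ whenever $\xi_{k-1}=\phi^{k-1}(H)$. So $\phi$ maps good factors onto good factors.

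Finally, a power of $\phi$ maps each old factor onto a factor $B$ with $\psi(B)=B$, where $\psi(h)=x\phi^j(h)x^{-1}$ for some $x\in H$ and $j\geq1$. Then $B\leq\bigcap_i\psi^i(H)$, and this intersection is $H_\xi$ for some $\xi$. So $\phi^k(B)$ lies in a good factor. We have a marking of smaller complexity, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expansion}}
A \emph{natural edge} of $S_k$ is a segment between adjacent branch points. There are at most $E=3r+2n$ orbits of these, and each determines a partition of the ends of $S_k$ into two sets.

Choose a $\phi$-equivariant piecewise linear map $T_0\to T_0$. It is a quasi-isometric embedding, because $H$ acts on $T_0$, and through $\phi$ on $S_1$, with the same elliptic subgroups. It sends the axis of $h$ to within uniformly bounded Hausdorff distance of the axis of $\phi(h)$. So it induces quasi-isometries $S_k\to S_{k+1}$ whose constants are independent of $k$. Branch points are centres of triples of ends, and quasi-isometries coarsely preserve these centres. Hence there is a function $\theta(x)=c(x+1)$, with $c\geq2E$, such that a natural edge of either tree which is longer than $\theta(x)$ has a \emph{partner} in the other: a natural edge longer than $x$ which determines the corresponding partition.

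Put $L_0=1$ and $L_{i+1}=\theta(\theta(L_i))$. By Lemma \ref{lem:girth}, choose $k$ with $\gamma_k>2EL_E$. For some $L\in\{L_0,\ldots,L_E\}$, no natural edge of $S_k$ has length in the interval $(L,\theta(\theta(L))]$. Call a natural edge of $S_k$ \emph{long} if it is longer than $L$, and a natural edge of $S_{k+1}$ \emph{long} if it is longer than $\theta(L)$. Taking partners is a bijection between the long edges of the two trees. Let $\overline S_k$ and $\overline S_{k+1}$ be obtained by collapsing all the other natural edges. A tree is determined by the nesting of its half-trees, so we have a $\phi$-equivariant isomorphism $\overline S_k\to\overline S_{k+1}$.

Since $\gamma_k>2EL$, each component collapsed in $S_k$ projects to a subtree of $\Gamma_k$ with at most one marked vertex. So it has diameter at most $2EL\leq\theta(L)$, and the non-trivial vertex stabilisers of $\overline S_k$ are the factors in $\phi^k(H)$. Each natural edge of $S_{k+1}$ is a union of natural edges of $S_k$. If it is long then it contains a long edge of $S_k$, by the diameter bound, and otherwise it does not, by its length. So the inclusion $S_{k+1}\subseteq S_k$ induces an injective map $\overline S_{k+1}\to\overline S_k$.

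Composing, we obtain an injective $\phi$-equivariant map $f:\overline S_k\to\overline S_k$ for the base $\phi^k(H)$. After reparametrising along edges, it satisfies (E1) and (E3).

The edges $e$ for which $f^j(e)$ has bounded length form an $f$-invariant subforest. It contains no axis, by Lemma \ref{lem:girth} and because translation lengths in $\overline S_k$ and in $T_0$ are comparable. So its components have bounded diameter, and collapsing them does not change the non-trivial vertex stabilisers. The induced map is injective, and satisfies (E2) as well. \qed

\section{Conjugacy in the presence of an expansion}
\label{sec:conj}
Throughout this section, $H$ is torsion-free hyperbolic and $(T,f)$ is an automorphic expansion for $H$. We prove that $G=H\ast_\phi$ is efficient. Edges have length $1$, so $f$ does not decrease distances and $f^\mu$ at least doubles them.

\subsection{Frames}
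Let $T_\infty$ be the direct limit of $T$ under $f$. The group $G$ acts on it, with $t^{-1}$ extending $f$, and $T_\infty=\bigcup_it^iT$. A \emph{level} is a coset $y=aH$. It carries the simplicial tree $T_y=aT\subseteq T_\infty$. Its \emph{successor} is $y^+=atH$, and $y^{+j}$ denotes its $j$-th successor. The tree $T_y$ is a union of edges of $T_{y^+}$, and any two levels have a common successor. No non-trivial element of $K$ fixes a non-degenerate arc.

A \emph{vertex} of $T_\infty$ is a vertex of some $T_y$. Each is a translate of a vertex $v\in T$ whose image in $T/H$ is $f$-periodic. We choose one such \emph{standard} vertex in each $G$-orbit. By (E3), $G_v\cap K=H_v$, and so $G_v=H_v\rtimes\Z$. This group is efficient by Theorem \ref{thm:auto}.

A \emph{frame} is a pair $(y,e)$, where $e$ is an edge of $T_y$. The group $G$ acts freely on frames, with finitely many orbits. Fix \emph{standard} frames of level $H$ representing these orbits, one of them being $\varepsilon_0=(H,e_0)$, and fix an endpoint $o$ of $e_0$. A frame is \emph{near} if it is a translate of a standard frame by a short element. An endpoint of a near frame is a \emph{near vertex}. Note that an element which takes a near frame to a near frame is short.

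A \emph{vertical step} is a pair of frames $(y,e)$, $(y^+,e')$ with $e'\subseteq e$. There are finitely many orbits of these, so each frame belongs to boundedly many. A \emph{horizontal step} is a pair $(y,e)$, $(y,e')$ of frames with a common vertex. For each generator $a$ of $G$, fix a sequence of steps from $\varepsilon_0$ to $a\varepsilon_0$. A word of length $N$ representing $g$ then defines a \emph{chain} of $O(N)$ near frames from $\varepsilon_0$ to $g\varepsilon_0$. Its steps come from a fixed finite set of orbits, and the union of its edges is connected.

\begin{lemma}
\label{lem:overlap}
Let $(y,e)$ be a frame with $y^{+i}=H^{+j}$ for some $i,j\lesssim N$. If $e$ shares a non-degenerate arc with the convex hull of the edges of two near frames, then $(y,e)$ is near.
\end{lemma}

\begin{proof}
The two near frames are joined by a chain, whose edges cover their convex hull. So $e$ overlaps the edge of a near frame $(y',e')$. The levels $y$ and $y'$ reach a common successor in $O(N)$ steps. Choose an edge of that level inside $e\cap e'$. It is joined to each of $(y,e)$ and $(y',e')$ by $O(N)$ vertical steps.
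\end{proof}

For the algorithms, elements are given as $t^iut^{-j}$, with $i,j$ in unary and $u$ a compressed word in $H$. Frames, levels and vertices are given as translates of standard ones. Finitely many vertices can be written as vertices of a single tree $t^iT$. Geodesics in $T$ correspond to normal forms for the graph of groups $\Gamma=T/H$, and these are shortlex words in the free product of the vertex groups with the free group on the edges. By Theorem \ref{thm:HLS} we can therefore, in polynomial time, compute distances and medians in $T$, find the $j$-th edge of a geodesic for $j$ in binary, and apply $f^k$ for $k$ in unary. We also need to pass to earlier levels.

\begin{lemma}
\label{lem:back}
Given a level $y$ and a frame $(y^+,e')$, we can in polynomial time find the frame $(y,e)$ with $e\supseteq e'$, or determine that there is none.
\end{lemma}

\begin{proof}
There are boundedly many vertical steps to try, so it suffices to test two levels for equality. This amounts to deciding whether a compressed word $u$ lies in $\phi^k(H)$, with $k$ in unary. Orient $e_0$. As $H$ acts freely on edges, $u\in\phi^k(H)$ if and only if the geodesic spanned by $f^k(e_0)$ and $uf^k(e_0)$ is the $f^k$-image of a geodesic whose end edges are $e_0$ and a translate of $e_0$, the latter mapping onto $uf^k(e_0)$ with the right orientation.

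Record a geodesic as a string of letters $(a,E)$, where $E$ is an oriented edge of $\Gamma$ and $a$ is the vertex group element read just before it. A straight-line program for a normal form yields one for this string, over an alphabet of polynomial size. This is because each production completes at most one new vertex group element, and we can test these for equality.

Build an automaton with one state for each oriented edge $E$ of $\Gamma$, meaning that $f^k(E)$ has just been read. If $E'$ can follow $E$, add transitions from $E$ to $E'$ labelled by the compressed string for $f^k(E')$, whose first letter records the turn taken. If the vertex between $E$ and $E'$ has trivial group, there is one possible turn. Otherwise, by (E3), every element of the image vertex group is possible, and we add a transition for each relevant letter of the alphabet. By (E3) and the injectivity of $f^k$, distinct transitions leaving a state begin with distinct letters. For deterministic automata with compressed labels, acceptance of a compressed word is decidable in polynomial time, by a theorem of Je\.{z} \cite{Jez14}.
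\end{proof}

\begin{lemma}
\label{lem:vertex}
Let $g$ be a word of length $O(N)$ which fixes a near vertex $p$, and let $v$ be the standard vertex in the orbit of $p$. Then there is a short element $a$ with $av=p$ such that $a^{-1}ga$ has length $O(N)$ in $G_v$. Given $g$ and $p$, we can compute such a word for $a^{-1}ga$ in polynomial time.
\end{lemma}

\begin{proof}
The stabiliser $G_p$ acts freely, with finitely many orbits, on the frames having $p$ as an endpoint. We retract all frames onto these. Given $(y,e)$, let $y'$ be the first of $y,y^+,\ldots$ such that $p$ is a vertex of $T_{y'}$. Let $\rho(y,e)$ be the frame of level $y'$ which leaves $p$ in the direction of $e$. If $p$ is interior to $e$ there are two such frames, and we choose between them $G_p$-equivariantly.

We claim that $\rho$ sends the steps of a chain into a fixed finite set of $G$-orbits of pairs. Let $y$ be the earlier level in a step. Suppose that $p$ is a vertex of $T_y$. The image of a vertical step is then a vertical step. The two frames of a horizontal step either have the same image, or both contain $p$ and are fixed by $\rho$. Suppose instead that $p$ is not a vertex of $T_y$, so that both frames give the same level $y'$. If $p\notin T_y$, they have the same image. Otherwise $p$ is interior to an edge of the level just before $y'$, and both images are among the two edges of $T_{y'}$ at $p$ inside that edge. This proves the claim.

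Apply $\rho$ to a chain from $\varepsilon_0$ to a near frame at $p$. This shows that $\rho(\varepsilon_0)$ is near. Now apply $\rho$ to the chain of $g$. We obtain frames $a_j\varepsilon_j'$ for $0\leq j\leq l\lesssim N$, where $a_jv=p$ and the $\varepsilon_j'$ are representatives for the $G_v$-orbits of frames at $v$. Moreover $a_0$ is short, $a_l=ga_0$, and the elements $a_j^{-1}a_{j+1}$ lie in a fixed finite subset of $G_v$. Their product is $a_0^{-1}ga_0$.

To compute $\rho(y,e)$, take a common successor of $y$ and a level at which $p$ is a vertex, and find there the first edge from $p$ towards $e$. Then use Lemma \ref{lem:back} to step back towards $y$ for as long as $p$ remains an endpoint. For the last frame of the chain we take $g\rho(\varepsilon_0)$. The elements $a_j^{-1}a_{j+1}$ are identified using Theorem \ref{thm:HLS}.
\end{proof}

A point is fixed by $g$ exactly when its translate by $x^{-1}$ is fixed by $x^{-1}gx$. So if $g$ and $h$ each fix a unique point of $T_\infty$, and both points are near vertices, then Lemma \ref{lem:vertex} reduces both of our questions for $g$ and $h$ to the efficient group $G_v$.

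Conjugate elements have equal heights. After inverting and conjugating by short powers of $t$, we may assume that our inputs are
\[
g=ut^{-n},\qquad h=u't^{-n},\qquad n\geq0,
\]
where $g$ and $h$ are short and $u,u'\in H$ are given as compressed words of size $O(N)$. In particular, the logarithms of $d(o,go)$ and $d(o,g^2o)$ are $O(N)$, and similarly for $h$.

\subsection{Non-zero height}
Suppose that $n>0$. Then $g$ acts on $T$ as $uf^n$, so $g^i$ multiplies distances by at least $2^{\lfloor in/\mu\rfloor}$. Also $T_\infty=\bigcup_ig^{-i}T$. Hence $g$ fixes at most one point of $T_\infty$. Any fixed point lies in $T$, and is a vertex of $T$ if it is a vertex of any level. Call $x\in T$ \emph{advancing} if $gx\neq x$ and $gx\in[x,g^2x]$.

\begin{lemma}
\label{lem:canonical}
Exactly one of the following holds.
\begin{enumerate}
\item $g$ fixes a vertex.
\item $g$ fixes an interior point of an edge $e(g)$ of $T$.
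\item $g$ has no fixed point, and the advancing points form a ray. We then write $e(g)$ for the edge of $T$ in which this ray sets out.
\end{enumerate}
In case \textup{(1)} the vertex is near. In the other cases, the frame $g^i(H,e(g))$ is near for some $i\geq0$. In polynomial time we can determine the case and find the near vertex or frame.
\end{lemma}

\begin{proof}
Let $I=[o,go]$, let $w$ be the median of $o$, $go$ and $g^2o$, and put $z=g^{-1}w\in I$. If $z$ comes strictly before $w$ on $I$, then $[w,gw]\subseteq[w,g^2o]$ meets $[z,w]$ only in $w$, and so $w$ is advancing. Otherwise $g$ maps $[o,z]$ onto $[go,w]$, reversing direction along $I$, and so $g$ fixes a point $p\in I$.

Thus if $w$ is not advancing, there is a fixed point $p\in I$. A vertex $x\in I$ comes strictly before $p$ if and only if the projection of $gx$ to $I$ comes strictly after $x$. So we can locate $p$ by binary search. A frame of level $H$ containing $p$ is near, by Lemma \ref{lem:overlap}.

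Now suppose that $w$ is advancing. Then $A=\bigcup_{i\in\Z}g^i[w,gw]$ is a $g$-invariant open arc, along which $g$ moves points forwards. Let $e_1$ be the first edge of $[w,gw]$, and let $D=d(w,gw)$. The frame $(H,e_1)$ is near, and $\log D\lesssim N$.

\emph{Suppose that $A\subseteq T$.} The points $g^{-j}w$ converge to a fixed point $p$, with $d(p,w)\leq2\mu D$. Let $w'$ be the far endpoint of $e_1$. For some $i$ with $in\lesssim N$, the arc $(p,w']$ has length less than $1$ in the metric of $g^iT$. It then contains no vertex $x$ of $g^{i+1}T$, as otherwise $x$ and $g^{-1}x$ would be two vertices of $g^iT$ on this arc. So the edge of $g^{i+1}T$ containing $e_1$ also contains $p$. The corresponding frame is near by Lemma \ref{lem:overlap}, and we are in case (1) or (2).

\emph{Suppose that $A\not\subseteq T$.} Then $A\cap T$ is a closed ray, with origin $q$ say. If $x\in T\setminus A$ projects to $x'\in A$, then $[x,gx]$ and $[gx,g^2x]$ overlap in $[gx',gx]$. So $x$ is neither fixed nor advancing, and we are in case (3), with ray $A\cap T$.

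For $i\geq1$, the point $g^iq$ is a vertex of $T$, since $A\cap T$ enters the subcomplex $g^iT$ there. In particular $d(gq,g^2q)\geq1$. The displacement $d(x,gx)$ is non-decreasing along the ray, because $g$ does not decrease distances. Let $i\geq1$ be least with $e_1\not\subseteq g^iT$. Then $w$ does not come before $g^{i-1}q$, so if $i\geq2$ we have
\[
D\geq d(g^{i-1}q,g^iq)\geq2^{\lfloor(i-2)n/\mu\rfloor}.
\]
Hence $in\lesssim N$. As $ge_1\subseteq g^iT$, the ray $A\cap g^iT$ sets out within the convex hull of $e_1\cup ge_1$. So $g^i(H,e(g))$ is near by Lemma \ref{lem:overlap}.

The levels $g^it^jH$, for $0\leq j<n$, form a line in which each level is the successor of the one before. Using Lemma \ref{lem:back}, follow the frames containing $e_1$ backwards along this line for $CN$ steps, with $C$ a large constant. If this succeeds then $A\subseteq T$, and we have found a near frame containing $p$. If it fails, we have found $i$. Binary search, with the same procedure as a test, then finds the first edge of the ray which lies in $g^iT$, and the frame of level $g^iH$ containing it.
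\end{proof}

\begin{lemma}
\label{lem:nonzero}
Both conclusions of Theorem \ref{thm:main} hold for elements of non-zero height.
\end{lemma}

\begin{proof}
Suppose that $x^{-1}gx=h$. The levels $y=H$ and $y=xH$ both satisfy $g^{-1}y=y^{+n}$, and they have a common successor. It follows that $xH=g^it^jH$ for some $i\in\Z$ and $0\leq j<n$. So $h$ is conjugate to $g$ if and only if it is conjugate, by an element of $H$, to one of the $n$ short elements $t^{-j}gt^j=\phi^j(u)t^{-n}$. We treat each of these in turn, and rename it $g$.

The three cases of Lemma \ref{lem:canonical} are invariant under conjugation by $H$. Case (1) is dealt with by Lemma \ref{lem:vertex}. In the other cases, let $g^i(H,e(g))$ and $h^{i'}(H,e(h))$ be the near frames that we have found. If $x\in H$ and $x^{-1}gx=h$, then $xe(h)=e(g)$. Hence $g^ixh^{-i'}=g^{i-i'}x$ is a conjugator taking the second frame to the first. At most one element of $G$ does this, and it is short. We compute it, and test whether it conjugates $g$ to $h$.
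\end{proof}

\subsection{Height zero}
The difficulty here is that two elements of $H$ may become conjugate in $H$ only after many applications of $\phi$. We show that this happens along finitely many axes, up to the action of $G$.

Two levels of the same height \emph{merge at depth $j$} if $j$ is least such that their $j$-th successors are equal. Given $j_0\geq1$, call a pair $(y,A)$ \emph{special} if $A$ is the axis of a hyperbolic element in the stabiliser of $y$, and there are levels $y_1,y_2$ which merge at depth $j_0$, with $y_1^{+j_0}=y$ and $A\subseteq T_{y_1}\cap T_{y_2}$.

\begin{lemma}
\label{lem:special}
For a suitable $j_0$, there are only finitely many $G$-orbits of special pairs.
\end{lemma}

\begin{proof}
Consider pairs of oriented frames, of the same height, whose edges begin with a common arc. Such a pair is determined up to the action of $G$ by the orbits of its two members, because no non-trivial element of $K$ fixes an arc. So there are finitely many orbits of these pairs. Choose $j_0$ greater than the depth at which the levels of any such pair merge.

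If $y_1$ and $y_2$ merge at depth $j_0$, then $T_{y_1}\cap T_{y_2}$ has no branch point, since a branch point would be a vertex of both trees at which two edges begin with a common arc. So a special pair has $A=T_{y_1}\cap T_{y_2}$. Choose an edge $e$ of $T_y$ on $A$. There are finitely many orbits of frames $(y,e)$, and each is contained in boundedly many frames lying $j_0$ vertical steps back. This leaves finitely many possibilities for $(y,y_1,y_2)$.
\end{proof}

\begin{lemma}
\label{lem:deep}
Let $A$ be the axis of a hyperbolic element of $H$. If $(t^jH,A)$ is special for some $j\geq j_0$, then the least such $j$ is bounded independently of $A$.
\end{lemma}

\begin{proof}
Put $y_i=t^iH$. The elements of $t^iHt^{-i}$ which preserve $A$ form an infinite cyclic group $\langle\omega_i\rangle$. Let $d_i$ be the index of $\langle\omega_i\rangle$ in $\langle\omega_{i+1}\rangle$. The level $y_i$ has $d_i$ translates under $\langle\omega_{i+1}\rangle$. Each has successor $y_{i+1}$, and the tree of each contains $A$. So $d_i$ is bounded.

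If $d_i>1$ and $i+1\geq j_0$, then $y_{i+1-j_0}$ and its translate by $\omega_{i+1}$ merge at depth $j_0$, so $(y_{i+1},A)$ is special. For the least $j$ we therefore have $\langle\omega_{j_0-1}\rangle=\langle\omega_{j-1}\rangle$. The translation length of $\omega_{j-1}$ in $T_{y_j}$ is then at least $2^{\lfloor(j-j_0)/\mu\rfloor}$. It is also $d_{j-1}$ times that of $\omega_j$, which is bounded by Lemma \ref{lem:special}.
\end{proof}

\begin{lemma}
\label{lem:zero}
Both conclusions of Theorem \ref{thm:main} hold for elements of height zero.
\end{lemma}

\begin{proof}
Let $u,u'\in H$ be non-trivial and short. If $u$ is elliptic in $T$, then it fixes a unique point of $T_\infty$. This is a vertex on $[o,uo]$, so it is near, and Lemma \ref{lem:vertex} applies. If $u$ is hyperbolic in $T$, it fixes no point of $T_\infty$. So we may assume that $u$ and $u'$ are both hyperbolic. We write $\ell$ for translation length in $T$, so $\log\ell(u)\lesssim N$, and similarly for $u'$.

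We use the following observation. Suppose that $a\in H$ is short and hyperbolic, that $x\in H$, and that the axis of $x^{-1}ax$ contains the edge of a near frame $\varepsilon$ of level $H$. After multiplying $x$ on the left by a power of $a$, the frame $x\varepsilon$ lies on $[o,ao]$. It is then near by Lemma \ref{lem:overlap}, and so $x$ is short.

Suppose that $x^{-1}ux=u'$. Write $x=t^ix_0t^{-j}$, with $x_0\in H$ and $i,j\geq0$ minimal, so that $x_0^{-1}\phi^i(u)x_0=\phi^j(u')$. If $j<j_0$, then
\[
2^{\lfloor i/\mu\rfloor}\leq\ell(\phi^i(u))=\ell(\phi^j(u'))
\]
gives $i\lesssim N$. By the observation, $x_0$ can be chosen short. The case $i<j_0$ is symmetric.

Suppose that $i,j\geq j_0$, and let $A$ be the axis of $u$. It lies in the trees of both $H$ and $xH$, and the first common successor of these levels is $t^iH$. So $(t^iH,A)$ is special. By Lemmas \ref{lem:special} and \ref{lem:deep}, there is a bounded $k$ such that $\phi^k(u)$ is conjugate in $H$ to $\omega^a$, where $\omega$ belongs to a fixed finite set of hyperbolic elements. Here $\log|a|\lesssim N$, and by the observation the conjugator can be chosen short. In the same way $u'$ is conjugate, by a short element, to some $\omega'^{\,b}$ with $\log|b|\lesssim N$.

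It remains to conjugate $\omega^a$ to $\omega'^{\,b}$. Let $A$ now denote the axis of $\omega$, and let $G_A$ be its stabiliser. Fix, depending only on $\omega$ and $\omega'$, an element $c$ taking the axis of $\omega'$ to $A$. Every conjugator lies in $G_Ac$. The group $G_A\cap K$ is an ascending union of infinite cyclic groups, so it embeds in $\mathbb Q$ with $\omega\mapsto1$ and $c\omega'c^{-1}\mapsto\beta$, say. Conjugation gives an action of $G_A/(G_A\cap K)$ on it. This quotient is cyclic, and is generated by the image of a fixed element $s$, which acts as multiplication by some $\delta\in\mathbb Q^\times$. So $a=\delta^l\beta b$ for some $l\in\Z$, and then $s^lc$ is a conjugator. If $\delta=\pm1$ we can take $l\in\{0,1\}$. Otherwise $|l|\lesssim\log|a|+\log|b|\lesssim N$.

In every case there is a short conjugator. Hence $u$ and $u'$ are conjugate in $G$ if and only if $\phi^i(u)$ and $\phi^j(u')$ are conjugate in $H$ for some $i,j\lesssim N$. By Theorem \ref{thm:HLS}, we can test all such pairs in polynomial time.
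\end{proof}

\section{Ascending HNN-extensions of hyperbolic groups}
\label{sec:main}
We now assemble the results of the introduction.

\begin{theorem}[Theorem \ref{thm:main}]
\label{thm:mainBODY}
Every ascending HNN-extension of a torsion-free hyperbolic group has linear conjugator length, and its Conjugacy Problem is decidable in polynomial time.
\end{theorem}

\begin{proof}
Take a base $H$ as in Theorem \ref{thm:expansion}. It is hyperbolic, and it is torsion-free because $K$ is. If $\phi(H)=H$, apply Theorem \ref{thm:auto}. Otherwise, apply Lemmas \ref{lem:nonzero} and \ref{lem:zero}.
\end{proof}

\begin{corollary}[Corollary \ref{cor:free}]
\label{cor:freeBODY}
Every finitely generated subgroup of an ascending HNN-extension of a free group, of any rank, is efficient.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.1]{Lin25}, such a subgroup is either free, or hyperbolic relative to finitely many ascending HNN-extensions of finitely generated free groups. Apply Theorems \ref{thm:mainBODY} and \ref{thm:relhyp}.
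\end{proof}

\begin{theorem}[Theorem \ref{thm:dynamics}]
\label{thm:dynamicsBODY}
Let $\phi$ be an injective endomorphism of a torsion-free hyperbolic group $H$. For $u,v\in H$ and $n\geq0$, the existence of $p,q\geq0$ such that $\phi^p(u)$ is $\phi^n$-twisted conjugate to $\phi^q(v)$ is decidable in time polynomial in $|u|+|v|+n$. If such a pair exists, then there is one with $p,q\leq C(|u|+|v|+n)$.
\end{theorem}

\begin{proof}
As in \cite{Log22}, for $x\in H$ the element $t^qxt^{-p}$ conjugates $vt^{-n}$ to $ut^{-n}$ if and only if $\phi^p(u)=x^{-1}\phi^q(v)\phi^n(x)$. An element of length $L$ in $H\ast_\phi$ can be written in this form with $p,q\leq2L$. The result therefore follows from Theorem \ref{thm:mainBODY}.
\end{proof}

Every element of $H$ is $\phi$-twisted conjugate to its image under $\phi$. So the case $n=1$ shows that $\phi$-twisted conjugacy in $H$ is decidable in polynomial time.

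\end{document}
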